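\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amssymb,amsmath,hyperref,enumitem,parskip}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\renewcommand{\H}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Reeb flows transverse to foliations in every odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed almost contact manifold receives a degree one map, normally bordant to the identity, from a closed manifold with a Reeb flow transverse to a foliation. The contact structure is a linear perturbation of the foliation, and its Reeb flow has no contractible orbits. Such flows therefore occur in every odd dimensional complex or framed bordism class, and every finite complex is a homotopy retract of a manifold carrying one. This addresses Zung's question about higher dimensions. The main tool is a fibre product of an iterated open book with a foliation that has a log plurisuperharmonic transverse measure.
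\end{abstract}

\maketitle

\section{Introduction}

Eliashberg and Thurston showed that taut foliations of 3-manifolds give rise to tight contact structures \cite{ET}. Zung determined when the contact structure can be chosen with Reeb flow transverse to the foliation: for $C^2$ foliations, this is possible exactly when there is no invariant transverse measure \cite{Z}. Closed Reeb orbits are then closed transversals, so none is contractible and the contact structure is \emph{hypertight}. His proof produces a transverse measure whose density is strictly log superharmonic on the leaves. He asked what can be said in higher dimensions, and singled out log plurisuperharmonic measures as the natural analogue.

If the Reeb flow of $\alpha$ is transverse to a codimension one foliation, then $d\alpha$ is symplectic on every leaf. The foliation is thus a strong symplectic, or 2-calibrated, foliation \cite{MT,GNT} of a special kind, since its closed 2-form is exact. Products with closed symplectic manifolds, which supply the usual examples of strong symplectic foliations, are excluded by Stokes' theorem. Bertelson and Meigniez deformed many foliations to contact structures by flexible methods \cite{BM}, but their theorem says nothing about the Reeb flow. In the other direction, Gironella and Yu found strong symplectic foliations that have no contact approximations compatible with the symplectic form \cite{GY}. In dimensions above three, the examples of transverse Reeb flows known to us all derive from the solvmanifolds of Geiges and of Massot--Niederkr\"uger--Wendl \cite{Ge94,MNW}.

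This scarcity, together with the strong constraints in dimension three, suggests that such flows might exist only on very special manifolds. We prove that, up to bordism, they exist on all manifolds on which a contact structure exists.

\begin{thm}\label{thm:main}
Let $(M,\xi)$ be a closed, connected almost contact manifold of dimension $2n+1\geq3$. There are a closed, connected manifold $M'$, a smooth transversely affine foliation $\F'=\ker\tau$ on $M'$, a 1-form $\beta$ on $M'$, and a map $f\colon M'\to M$ with the following properties.
\begin{enumerate}
\item For all small $\eps>0$, the forms $\tau+\eps\beta$ and $-\tau+\eps\beta$ are contact forms of opposite signs, and $u\tau+\eps\beta$ makes $[-1,1]_u\times M'$ a Liouville domain.
\item Both Reeb flows are transverse to $\F'$, and neither has a contractible closed orbit.
\item The map $f$ has degree one and is covered by a stable complex isomorphism $T\F'\cong f^*\xi$. The resulting normal map is normally bordant to the identity of $M$.
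\end{enumerate}
\end{thm}

Call a closed, connected manifold \emph{Reeb foliated} if it carries data satisfying (1) and (2). In dimension three, the Liouville domains in (1) go back to McDuff and Mitsumatsu \cite{McD,Mi}; see \cite{Mas} for their relation to Zung's theorem.

\begin{cor}\label{cor:bordism}
Let $X$ be a connected CW complex and let $n\geq1$. Every class in $\Omega^U_{2n+1}(X)$ or in $\Omega^{\mathrm{fr}}_{2n+1}(X)$ is represented by a Reeb foliated manifold. In particular, a class in $H_{2n+1}(X;\mathbb Z)$ is represented by a Reeb foliated manifold if and only if it is represented by a stably complex manifold. Every closed, connected, oriented $(2n+1)$-manifold receives a map of nonzero degree from a Reeb foliated manifold.
\end{cor}

Thus no bordism invariant obstructs transverse Reeb flows, hypertightness, or convex symplectic structures on $[-1,1]\times M'$. Stein fillability behaves differently: it is obstructed by a bordism class \cite{BCS}.

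A closed orientable 3-manifold with a Reeb flow transverse to a foliation is aspherical and has torsion free fundamental group. Nothing of this kind survives in higher dimensions.

\begin{cor}\label{cor:retract}
Let $n\geq2$. Every finite connected complex of dimension at most $n$ is a homotopy retract of a Reeb foliated $(2n+1)$-manifold. In particular, every finitely presented group is a retract of the fundamental group of a Reeb foliated 5-manifold.
\end{cor}

Both corollaries are proved in Section~\ref{sec:topology}. Theorem~\ref{thm:main} is not a full analogue of Zung's theorem. We do not characterize the foliations that admit transverse Reeb flows, and we do not decide whether $M$ itself carries one. In dimension three the passage to $M'$ is unavoidable, as $S^3$ shows.

The proof combines two maps to $\C^{n+1}$. The first comes from $M$. We choose a contact structure on $M$, which may be overtwisted, then an open book, then an open book of the binding, and so on. These assemble into a map $H$ from part of the symplectization $SM$ to a polydisc. The second comes from a foliated manifold $N$ with a log plurisuperharmonic transverse measure. Such a measure makes the normal bundle of the foliation positive, although the bundle is topologically trivial. Its leafwise holomorphic sections can then be read as functions, and we obtain a map $g\colon N\to\C^{n+1}\setminus0$. We set
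\[
M'=\{(x,y)\in SM\times N \mid H(x)=g(y)\}.
\]
The foliation of $M'$ is pulled back from $N$, which keeps Reeb orbits from being contractible. The degree of $M'$ over $M$ is controlled by the degree of $g$, which we are free to prescribe.

The role of the open book is modelled on Eliashberg's capping construction \cite{El} and its extension to higher dimensions by D\"orner--Geiges--Zehmisch \cite{DGZ}. There the pages are spread over a disc. Here they are spread over the complement of a null-homologous divisor, and this is what preserves exactness. The use of an open book as a map to $\C$ is due to Bourgeois \cite{Bo}, and the individual steps are related to the fibre sums and branched covers of Geiges \cite{Ge97}. The statement is inspired by the theorem of Fine and Panov that every closed oriented even dimensional manifold is dominated by a symplectic manifold \cite{FP}, whose proof is unrelated.

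\section{Examples}

\begin{ex}[torus bundles]\label{ex:torus}
The following manifolds come from the number theoretic construction in \cite{MNW}. Let $K$ be a totally real number field of degree $n+1$, with real embeddings $\sigma_0,\dots,\sigma_n$. Let $\mathcal O$ be its ring of integers and $U$ its group of totally positive units. Write $z_j=x_j+iy_j$ for the coordinates on the product $\H^n$ of upper half planes. The group $\mathcal O\rtimes U$ acts on $\H^n\times\R$ by
\[
z_j\mapsto\sigma_j(u)z_j+\sigma_j(a),\qquad t\mapsto\sigma_0(u)t+\sigma_0(a).
\]
By Dirichlet's unit theorem, the quotient $N$ is a closed manifold, a $T^{n+1}$-bundle over $T^n$. The level sets of $t$ descend to a transversely affine foliation $\F$. Since units in $U$ have norm one, the forms
\[
\tau=y_1\cdots y_n\,dt,\qquad \beta=\sum_j\frac{dx_j}{y_j}
\]
descend to $N$. For $n=1$ this is the weak foliation of an Anosov suspension, as in \cite[Example 2]{Z}.

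We need three properties. The function $-\log(y_1\cdots y_n)$ is strictly plurisubharmonic on each leaf. The invariant vector fields $y_j\partial_{x_j}$ trivialize $T\F$ as a complex bundle. Finally, no closed transversal is contractible, because $t$ is strictly monotone along its lifts.
\end{ex}

\begin{ex}[dimension three]
Let $M^3$ have an open book with connected binding, page $P$ and monodromy $\varphi$. Let $L$ be a null-homologous knot transverse to the foliation on the torus bundle $N^3$. The exterior of $L$ is foliated, and its leaves meet the boundary in meridians. The mapping torus of $\varphi$ is foliated by pages. Glue the two so that boundaries of pages go to meridians and the monodromy direction goes to a longitude. Collapsing the knot exterior to a solid torus gives a degree one map to $M$.

Along the leaves, a Liouville form on $P$ is convex at $\partial P$, while a meridian of $L$ is a concave boundary for the leaves of the exterior. Area therefore leaves the pages and escapes along the noncompact leaves of $N$. This is the model for our construction. In higher dimensions $\partial P$ is no longer a circle, and the gluing has to be repeated with an open book of $\partial P$.
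\end{ex}

\begin{ex}[the sphere]
The standard contact sphere has an open book whose page is a ball and whose binding is again a standard sphere. With these open books, $M'$ is topologically a cyclic branched cover of $N$ along a divisor. The degree of the cover is the integer $d$ chosen in Lemma~\ref{lem:H}.
\end{ex}

\section{Preliminaries}

Foliations are smooth, co-oriented and of codimension one. We write $\D$ for the open unit disc and $\lambda_\C=\frac12r^2d\theta$ for the standard Liouville form on $\C$.

\subsection{Almost contact structures and normal maps}
An \emph{almost contact structure} on $M^{2n+1}$ is a co-oriented hyperplane field $\xi$ with a complex structure. Every almost contact structure on a closed manifold is homotopic to a contact structure \cite{BEM}. Every stable complex structure on a closed odd dimensional manifold is induced by an almost contact structure \cite[Section 2]{BCS}.

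A \emph{normal map} to $(M,\xi)$ is a map $f\colon W\to M$ from a compact manifold, together with a stable real isomorphism $TW\cong f^*\xi$. It gives $W$ a stable complex structure. Normal maps from closed $(2n+1)$-manifolds form a bordism group $\Omega_{2n+1}(M;\xi)$. If $M$ is connected, constant maps from framed manifolds define a homomorphism $\Omega^{\mathrm{fr}}_{2n+1}\to\Omega_{2n+1}(M;\xi)$. The source of this homomorphism is a finite group, by Serre's theorem.

\subsection{Admissible forms}
Let $\F=\ker\tau$ be a foliation with leaves of dimension $2m$, and write $d\tau=\eta\wedge\tau$. The restriction of $\eta$ to the leaves is determined by $\tau$. Suppose $\beta$ is a 1-form such that $\omega=d\beta$ is symplectic on the leaves. We pair 1-forms by the leafwise Poisson bivector:
\[
m\,a\wedge b\wedge\omega^{m-1}=\{a,b\}\,\omega^m\quad\text{on }T\F .
\]
The pairing is zero when $m=0$. If $Z$ is the leafwise Liouville vector field of $\beta$, then $\{a,\beta\}=a(Z)$.

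We call $\beta$ \emph{admissible} if $d\beta$ is symplectic on the leaves and
\[
\{\eta,\beta\}<1 .
\]
Thus the Liouville flow is required to expand transverse distances more slowly than it expands $\omega$. On a closed manifold, admissibility is a $C^1$ open condition on $\beta$.

\begin{lem}\label{lem:contact}
Let $\beta$ be admissible on a closed foliated $(2n+1)$-manifold. For all small $\eps>0$, the forms $\pm\tau+\eps\beta$ satisfy conclusion (1) of Theorem~\ref{thm:main}, and their Reeb flows are transverse to the foliation.
\end{lem}

\begin{proof}
Orient the manifold by $\tau\wedge(d\beta)^n$ and put $\alpha_u=u\tau+\eps\beta$. For constant $u$, we have $(d\alpha_u)^n=\eps^n(d\beta)^n+nu\eps^{n-1}\eta\wedge\tau\wedge(d\beta)^{n-1}$. Hence
\[
\alpha_u\wedge(d\alpha_u)^n=\eps^n\Big(u\,(1-\{\eta,\beta\})\,\tau\wedge(d\beta)^n+\eps\,\beta\wedge(d\beta)^n\Big).
\]
For small $\eps$ this is positive at $u=1$ and negative at $u=-1$. Now regard $u$ as a coordinate. The top power of $d(u\tau+\eps\beta)$ is $(n+1)\eps^n\,du\wedge\tau\wedge(d\beta)^n$, so this 2-form is symplectic. Its primitive restricts to a positive contact form on each boundary component, so the Liouville field points outward. Finally, $d\alpha_{\pm1}=\eps\,d\beta$ on the leaves. This is nondegenerate, so the kernel of $d\alpha_{\pm1}$ is transverse to the leaves.
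\end{proof}

\subsection{Cutting by one equation}
For a complex valued function $F=F_1+iF_2$, set
\[
\kappa(F)=\{dF_1,dF_2\}.
\]
We say that $F$ \emph{cuts positively} if $\kappa(F)>0$ along $D=F^{-1}(0)$. In that case $D$ is a submanifold transverse to the leaves, and the induced foliation of $D$ has symplectic leaves. Moreover, $dF$ is an orientation preserving trivialization of their symplectic normal bundle.

The pairing on $D$ is given by Dirac's formula
\begin{equation}\label{eqn:dirac}
\{a,b\}_D=\{a,b\}+\frac{\{a,dF_1\}\{dF_2,b\}-\{a,dF_2\}\{dF_1,b\}}{\kappa(F)} .
\end{equation}
To see this, replace $a$ by $a+\kappa(F)^{-1}(\{a,dF_1\}dF_2-\{a,dF_2\}dF_1)$. The new covector has the same restriction to $D$ and pairs trivially with $dF_1$ and $dF_2$, so its pairings can be computed in the ambient leaf.

\subsection{Open books}\label{sec:open}
We use Giroux's theorem \cite{Gi}, with the normal form near the binding from \cite[Section 3]{DGZ}. Let $V$ be a closed, connected contact manifold of dimension $2k-1\geq3$. Then $V$ has an open book with binding $V'$ and fibration $\theta\colon V\setminus V'\to S^1$, and a contact form $\alpha$ with two properties.
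\begin{enumerate}
\item We have $d\theta\wedge(d\alpha)^{k-1}>0$ on $V\setminus V'$.
\item On a neighbourhood $V'\times\{r\leq2r_0\}$ of the binding,
\[
\alpha=a(r)\,\alpha_{V'}+\tfrac12r^2d\theta,
\]
where $\alpha_{V'}$ is a contact form, $a>0$ and $a'\leq0$.
\end{enumerate}
The pages and the binding may be taken connected. For $k\geq3$ this holds because the pages are Weinstein. For $k=2$ it is arranged by stabilization.

\subsection{Log plurisuperharmonic measures}\label{sec:levi}
Let $(N,\F)$ be Levi-flat, meaning that the leaves carry a smoothly varying complex structure $J$. In a foliation chart, write $\tau=\phi\,dt$. We call $\tau$ \emph{log plurisuperharmonic} if $-\log\phi$ is strictly plurisubharmonic on every leaf. Example~\ref{ex:torus} has this property.

On the leaves $\eta=d\log\phi$. Let $\beta$ be any 1-form that restricts to $\eta\circ J$ on the leaves. Then $d\beta$ is a K\"ahler form on each leaf. On every complex subspace $E\subset T\F$, the pairing computed in $E$ satisfies
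\begin{equation}\label{eqn:complex}
\{\eta,\beta\}_E=-\big|\eta|_E\big|^2\leq0 .
\end{equation}
In particular, $\beta$ is admissible.

The complexified normal bundle $\mathcal L$ of $\F$ is leafwise holomorphic, with local frame $\partial_t$. The metric $|\partial_t|=\phi$ has positive curvature. We use the following theorem of Ohsawa and Sibony \cite{OS}; see also \cite[Theorem 1.4]{HM}.

\begin{thm}[Ohsawa--Sibony]\label{thm:OS}
Let $\mathcal L$ be a positive CR line bundle on a closed orientable Levi-flat manifold of dimension at least three. For each $\ell$ and all large $k$, finitely many leafwise holomorphic $C^\ell$ sections of $\mathcal L^k$ define an embedding into a complex projective space.
\end{thm}

\section{Existence of transverse Reeb flows}\label{sec:existence}

In this section $M$ is a closed, connected contact manifold of dimension $2n+1$. We also fix a closed, connected Levi-flat manifold $N$ of the same dimension with a log plurisuperharmonic measure $\tau$, and take $\eta$ and $\beta$ as in Section~\ref{sec:levi}.

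\subsection{A tower of divisors}

\begin{lem}\label{lem:tower}
There are smooth functions $g_1,\dots,g_n\colon N\to\D$ such that the sets
\[
N_j=\{g_{j+1}=\dots=g_n=0\},\qquad 0\leq j\leq n,
\]
are nonempty, $g_j$ cuts $N_{j-1}$ positively out of $N_j$, and $\beta$ is admissible on every $N_j$.
\end{lem}

\begin{proof}
Let $\mathcal V$ be the span of the sections given by Theorem~\ref{thm:OS} with $\ell=2$. Since they define an embedding, $\mathcal V$ surjects onto the leafwise holomorphic 1-jets of $\mathcal L^k$ at every point.

Call an $r$-tuple in $\mathcal V^r$, where $r\leq n$, bad at $y$ if it vanishes at $y$ and its leafwise derivative there has rank less than $r$. The tuples that are bad at $y$ form a finite union of submanifolds of complex codimension at least $r+(n-r+1)=n+1$. These depend on $y$ in a $C^1$ fashion, and $\dim N=2n+1<2n+2$. So almost every tuple is bad nowhere.

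Start with an $n$-tuple that vanishes at some point with invertible leafwise derivative. Perturb it to a tuple $(\sigma_1,\dots,\sigma_n)$ for which no $(\sigma_{j+1},\dots,\sigma_n)$ is bad anywhere. A common zero persists.

Put $g_j=\tau^{k}(\sigma_j)$. In a chart, $g_j$ is $\phi^k$ times a leafwise holomorphic function. Thus $dg_j$ is complex linear on $T\F$ wherever $g_j=0$. It follows that each $N_j$ is transverse to the leaves and meets them in complex submanifolds, and that $\kappa(g_j)>0$ on $N_j$ along $N_{j-1}$. By \eqref{eqn:complex}, $\beta$ is admissible on $N_j$. All these conditions are $C^1$ open in the $g_j$. We may therefore replace the $g_j$ by smooth approximations, and then scale them to take values in $\D$.
\end{proof}

The set $N_0$ is a link transverse to $\F$, oriented by $\tau$. Choose a map $g_0$ from $N_0$ to the circle $\{|w|=\frac12\}$ of total degree $e=\pm1$, and extend it to a smooth map $N\to\D$. The sign $e$ will be fixed in Section~\ref{sec:topology}. Then
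\[
g=(g_0,\dots,g_n)\colon N\to\D^{n+1}\setminus0 .
\]
The preimage of the first coordinate axis is $N_0$, and all its components are cut out positively. So $g$ has degree $\pm1$ as a map to $\C^{n+1}\setminus0\simeq S^{2n+1}$, and this degree changes sign with $e$.

\subsection{The function associated with an open book}
Given a contact form $\alpha$ on $V$, we write the symplectization as $SV=(0,\infty)\times V$ with $\lambda=s\alpha$. Up to a canonical isomorphism, $(SV,\lambda)$ depends only on the contact structure.

\begin{lem}\label{lem:H}
Let $V$ be a closed, connected contact manifold of dimension $2k-1$. There are a contact form on $V$ and a smooth function $H\colon SV\to\C$ with the following properties.
\begin{enumerate}
\item $H=0$ where $s\leq1$, and $\kappa(H)>0$ where $s>1$.
\item On $\{|H|\leq1\}$, the function $s\partial_sH$ is bounded. For each $s_*>1$, the function $\kappa(H)$ is bounded away from zero on $\{|H|\leq1,\ s\geq s_*\}$.
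\item Suppose $k\geq2$, and let $V'$ be the binding, with any choice of contact form. For large $c$, there is a proper embedding
\[
\{s'\geq c\}\times\overline\D\longrightarrow\{s>1,\ |H|\leq1\},\qquad \{s'\geq c\}\subset SV',
\]
under which $H$ is the projection to $\overline\D$ and $\lambda=\lambda'+\lambda_\C$. We call its image the \emph{tube}. The function $s$ is bounded on the rest of $\{|H|\leq1\}$. For $|w|\leq1$, the level set $\{H=w,\ s>1\}$ is connected.
\item Suppose $k=1$. Then $s$ is bounded on $\{|H|\leq1\}$, and $H\colon\{s>1\}\to\C\setminus0$ is a covering of any prescribed degree $d\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\chi(s)$ with $\chi=0$ for $s\leq1$, with $\chi'>0$ for $s>1$, and with $\chi=\sqrt s$ for $s\geq2$. If $k=1$, take $\alpha=d\theta$ and $H=\chi(s)e^{id\theta}$.

Let $k\geq2$, and take an open book as in Section~\ref{sec:open}. Choose a nondecreasing function $\rho(r)$ which equals $r$ for $r\leq r_0$ and is constant near $r=2r_0$. Extend it by this constant to the rest of $V$, and set $H=\chi(s)\rho\,e^{i\theta}$. Then
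\begin{align*}
dH_1\wedge dH_2\wedge(d\lambda)^{k-1}
={}&\chi\chi'\rho^2s^{k-1}\,ds\wedge d\theta\wedge(d\alpha)^{k-1}\\
&+(k-1)\chi^2s^{k-2}\,ds\wedge\alpha\wedge(d\alpha)^{k-2}\wedge\rho\,d\rho\wedge d\theta .
\end{align*}
Suppose $s>1$. The first term is positive away from the binding. By the normal form, the second is nonnegative everywhere and positive along the binding. This proves (1).

For large $s$, the inequality $|H|\leq1$ forces $r<r_0$. There $H=w:=\sqrt s\,re^{i\theta}$, and
\[
\lambda=s\,a(|w|/\sqrt s)\,\alpha_{V'}+\tfrac12|w|^2d\theta .
\]
For fixed $w$, the function $s'=s\,a(|w|/\sqrt s)$ has derivative $a-\frac12ra'>0$ with respect to $s$, and it is comparable to $s$. So $s'$, the point of $V'$, and $w$ give the required coordinates on the tube. Changing the contact form on $V'$ only multiplies $s'$ by a positive function on $V'$.

On the tube $\kappa(H)=1$, and for $s\geq2$ we have $s\partial_sH=H/2$. Compactness of the remaining region gives (2). Finally, $\{H=w,\ s>1\}$ is a graph over a page if $w\neq0$, and is $(1,\infty)\times V'$ if $w=0$.
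\end{proof}

For $\eps>0$, write $H^\eps(s,v)=H(s/\eps,v)$. This function vanishes where $s\leq\eps$. Its tube is $\{s'\geq c\eps\}\times\overline\D$, on which $\lambda=\lambda'+\eps\lambda_\C$.

\subsection{Imposing one equation}
The next lemma is the main estimate. It lets us pass from a divisor to the manifold containing it without losing admissibility.

\begin{lem}\label{lem:step}
Let $P$ be a closed foliated manifold with an admissible form $\beta$. Let $g\colon P\to\D$ cut positively, and suppose that $\beta$ is admissible on $D=g^{-1}(0)$, which may be empty. Let $H\colon SV\to\C$ be as in Lemma~\ref{lem:H}.

Then there are $\eps^*>0$ and a $C^1$ ball $\mathcal B$ around $\beta$ with the following property. For $\eps<\eps^*$ and $\tilde\beta\in\mathcal B$, equip $SV\times P$ with the form $\lambda+\tilde\beta$ and the foliation pulled back from $P$. Then $H^\eps-g$ cuts positively, and $\lambda+\tilde\beta$ is admissible on
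\[
C=\{(x,y)\in SV\times P\mid H^\eps(x)=g(y)\}.
\]
\end{lem}

\begin{proof}
After a dilation of $SV$, we may use the function $F=H-g$ and the form $\eps\lambda+\beta$. The pairing on the product is $\eps^{-1}\{\cdot,\cdot\}_{SV}+\{\cdot,\cdot\}_P$, so
\[
\kappa(F)=\eps^{-1}\kappa(H)+\kappa(g).
\]
Define two functions on $P$ by
\[
b=\{\eta,\beta\},\qquad q=\{\eta,dg_1\}\{dg_2,\beta\}-\{\eta,dg_2\}\{dg_1,\beta\},
\]
where in this proof $g_1$ and $g_2$ denote the real and imaginary parts of $g$. On the product we have $\{\eta,dF_i\}=-\{\eta,dg_i\}$ and $\{dF_i,\eps\lambda+\beta\}=s\partial_sH_i-\{dg_i,\beta\}$. Wherever $\kappa(F)>0$ on $C$, formula \eqref{eqn:dirac} therefore gives
\begin{equation}\label{eqn:key}
\{\eta,\eps\lambda+\beta\}_C=b+\frac{q+E}{\eps^{-1}\kappa(H)+\kappa(g)},\qquad |E|\leq A\,|s\partial_sH|,
\end{equation}
with $A$ independent of $\eps$.

Along $D$, the same formula shows that $b+q/\kappa(g)=\{\eta,\beta\}_D<1$. Hence there are $\delta,\delta'>0$ such that $b\leq1-2\delta$ on $P$, and
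\[
\kappa(g)\geq\delta,\qquad b+\frac q{\kappa(g)}\leq1-2\delta\qquad\text{on }\{|g|<\delta'\}.
\]
Choose $s_*>1$ so close to $1$ that $|H|<\delta'$ and $A|s\partial_sH|<\delta^2$ wherever $s\leq s_*$.

Consider a point of $C$ with $s\leq s_*$. There $|g|<\delta'$, so $\kappa(F)\geq\kappa(g)\geq\delta$. Put $t=\kappa(g)/\kappa(F)\in(0,1]$. The right side of \eqref{eqn:key} equals
\[
(1-t)\,b+t\Big(b+\frac q{\kappa(g)}\Big)+\frac E{\kappa(F)}\leq1-\delta .
\]
This holds for every $\eps$.

On the part of $C$ with $s\geq s_*$, we have $|H|<1$. By Lemma~\ref{lem:H}(2), $\kappa(H)$ is bounded away from zero there, while $q$, $E$ and $\kappa(g)$ are bounded. So $\kappa(F)\to\infty$ uniformly as $\eps\to0$, and the right side of \eqref{eqn:key} is at most $1-\delta$ for small $\eps$.

The constants depend only on the values of $\beta$ and $d\beta$, and can be chosen uniformly on a small $C^1$ ball around $\beta$.
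\end{proof}

\subsection{The fibre product}
Put $V_0=M$. Apply Lemma~\ref{lem:H} to $V_0$, then to its binding $V_1$, and so on down to the circle $V_n$. At the last step we use a covering of degree $d$. Write $s_j$ and $\lambda_j$ for the coordinate and the Liouville form on $SV_j$, and $c_j$ for the constant defining the tube in $SV_j$.

Apply Lemma~\ref{lem:step} to $V_j$, $P=N_j$ and $g_j$, obtaining $\eps_j^*$ and $\mathcal B_j$. For $j=0$ the leaves of $P$ are points and $D$ is empty. Choose $\eps_n,\eps_{n-1},\dots,\eps_0$, in this order, so that
\begin{equation}\label{eqn:choices}
\eps_j<\eps_j^*,\qquad c_j\eps_j<\eps_{j+1},\qquad
\Big(\beta+\sum_{l<j}t_l\,g_l^*\lambda_\C\Big)\Big|_{N_j}\in\mathcal B_j\ \text{ for all }t_l\in[0,\eps_l].
\end{equation}
Let $H_j\colon SV_j\to\C$ be the function of Lemma~\ref{lem:H}, rescaled by $\eps_j$. From now on, subscripts on $H$ and $g$ index the steps.

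The tubes nest. They give open sets $SM=T_0\supset T_1\supset\dots\supset T_n$, with
\begin{equation}\label{eqn:tubes}
T_j\cong\{s_j>c_{j-1}\eps_{j-1}\}\times\D^j,\qquad \lambda_0=\lambda_j+\sum_{l<j}\eps_l\,w_l^*\lambda_\C\qquad(j\geq1).
\end{equation}
Here the first factor is a subset of $SV_j$, and the coordinates on $\D^j$ are $w_l=H_l$.

We extend the functions $H_j$ inductively. Suppose that $H_0,\dots,H_{j-1}$ have been defined, and let $\Omega_j\subset SM$ be the open set where all have modulus less than one. Regard $H_j$ as a function on $T_j\subset\Omega_j$. It is supported in $\{s_j\geq\eps_j\}\times\D^j$, which is closed in $\Omega_j$ by \eqref{eqn:choices}. So it extends smoothly by zero to $\Omega_j$. With $\Omega=\Omega_{n+1}$, we obtain
\[
H=(H_0,\dots,H_n)\colon\Omega\to\D^{n+1}.
\]

This map vanishes on $\{s_0\leq\eps_0\}$, and it is proper on $\Omega\cap\{s_0\geq\eps_0/2\}$. Indeed, suppose $s_0\to\infty$ along a sequence in $\Omega$. By Lemma~\ref{lem:H}(3), the sequence eventually lies in $T_1$ with $s_1\to\infty$, then in $T_2$, and so on. At the last step this contradicts Lemma~\ref{lem:H}(4). So $s_0$ is bounded on $\Omega$. If $H$ stays in a compact subset of $\D^{n+1}$ along a convergent sequence, then the limit lies in $\Omega_1,\Omega_2,\dots,\Omega$ in turn, by continuity.

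Define
\[
M'=\{(x,y)\in\Omega\times N\mid H(x)=g(y)\}.
\]
This set is compact, because $g$ has no zeros. Let $f\colon M'\to M$ and $p\colon M'\to N$ be the projections.

\begin{prop}\label{prop:geometry}
The set $M'$ is a closed $(2n+1)$-manifold, cut out transversely by $H-g$. The form $p^*\tau$ defines a foliation $\F'$ on $M'$, and $\lambda_0+\beta$ is admissible for it. There is an isomorphism of complex vector bundles
\begin{equation}\label{eqn:bundle}
T\F'\oplus\C^{n+1}\cong f^*\xi\oplus\C\oplus p^*T\F .
\end{equation}
Up to homotopy, the underlying real isomorphism is the one given by trivializing the normal bundle of $M'$ with $d(H-g)$.
\end{prop}

\begin{proof}
We impose the equations $H_i=g_i$ in decreasing order of $i$. Let $A_i\subset\Omega\times N$ be the set where those of index at least $i$ hold, so that $A_{n+1}=\Omega\times N$ and $A_0=M'$. We claim that, near $M'$, each $H_i-g_i$ cuts $A_i$ positively out of $A_{i+1}$.

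Fix $(x,y)\in M'$, and let $j$ be the largest index with $x\in T_j$. Then $H_{j+1},\dots,H_n$ vanish near $x$. We work near $(x,y)$ in the coordinates \eqref{eqn:tubes}.

For $i>j$, the equation reads $g_i=0$. It cuts $\Omega\times N_{i-1}$ positively out of $\Omega\times N_i$, by Lemma~\ref{lem:tower}.

For $i=j$, the equation does not involve the factor $\D^j$. By Lemma~\ref{lem:step}, it cuts positively. The result is $C_j\times\D^j$, where
\[
C_j=\{H_j=g_j\}\subset SV_j\times N_j .
\]

For $i<j$, the equation reads $w_i=g_i(y)$. Inductively, $A_{i+1}$ is identified with $C_j\times\D^{i+1}$, where the first factor carries the form
\[
\gamma_{i+1}=\lambda_j+\beta+\sum_{i<l<j}\eps_l\,g_l^*\lambda_\C .
\]
Let $\kappa_C$ be computed on $C_j$ using $d\gamma_{i+1}$. Then $\kappa(w_i-g_i)=\eps_i^{-1}+\kappa_C(g_i)$. On the leaves of $C_j$,
\[
\big(d(\gamma_{i+1}+t\,g_i^*\lambda_\C)\big)^n=\big(1+t\,\kappa_C(g_i)\big)(d\gamma_{i+1})^n .
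\]
By Lemma~\ref{lem:step} and \eqref{eqn:choices}, the left side is nowhere zero for $t\in[0,\eps_i]$. Hence $1+\eps_i\kappa_C(g_i)>0$, and the cut is positive. This proves the claim.

In particular, $M'$ is a manifold transverse to the leaves of $\Omega\times N$. Near $(x,y)$ it is identified with an open subset of $C_j$, compatibly with the projection to $N$. Under this identification, $\lambda_0+\beta$ becomes $\lambda_j+\beta+\sum_{l<j}\eps_lg_l^*\lambda_\C$. This form is admissible by Lemma~\ref{lem:step}.

Along $M'$, the leafwise tangent bundle of $\Omega\times N$ is the symplectic direct sum of $T\F'$ and the normal plane bundles of $A_i\subset A_{i+1}$. Each plane bundle is trivialized, preserving orientation, by $d(H_i-g_i)$, and so is trivialized as a complex line bundle up to homotopy. Since $T(SM)\cong\xi\oplus\C$, we obtain \eqref{eqn:bundle}. With respect to these trivializations, $d(H-g)$ is block triangular with identity blocks on the diagonal. This gives the last assertion.
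\end{proof}

\section{Topology of the fibre product}\label{sec:topology}

\begin{lem}\label{lem:connected}
The manifold $M'$ is connected.
\end{lem}

\begin{proof}
The subset of $M'$ where $H_n\neq0$ is the $d$-fold cyclic cover of $N\setminus N_{n-1}$ determined by $g_n/|g_n|$. It is connected, since $N\setminus N_{n-1}$ is connected and $g_n$ winds once around a meridian of $N_{n-1}$. We join an arbitrary point $(x,y)\in M'$ to this subset.

Let $j$ be the largest index such that $x\in T_j$ and $s_j(x)>\eps_j$. There is such an index because $H(x)\neq0$. If $j=n$, then $H_n(x)\neq0$ and we are done.

Otherwise $H_{j+1}(x)=\dots=H_n(x)=0$. Keep $y$ and $w_0,\dots,w_{j-1}$ fixed, and move $x$ within its level set of $H_j$ in $\{s_j>\eps_j\}$. By Lemma~\ref{lem:H}(3), we can move it until $s_{j+1}$ first reaches $\eps_{j+1}$. The path stays in $M'$. At its endpoint, $g_{j+1}$ is a submersion on $N_{j+1}$. We may therefore increase $s_{j+1}$ slightly and solve the equations for $y$ and the $w_l$. This increases $j$, and we repeat.
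\end{proof}

Now let $N$ be the manifold of Example~\ref{ex:torus}. Its invariant frame trivializes $T\F$ and defines a class $[N]\in\Omega^{\mathrm{fr}}_{2n+1}$. By \eqref{eqn:bundle}, $f$ is a normal map, and it induces the stable complex structure of $T\F'$.

\begin{prop}\label{prop:bordism}
If $d\,[N]=0$, then for one choice of the sign $e$ we have $[M',f]=[M,\mathrm{id}]$ in $\Omega_{2n+1}(M;\xi)$.
\end{prop}

\begin{proof}
Let $w^*=(0,\dots,0,\frac12)$. By \eqref{eqn:tubes} and Lemma~\ref{lem:H}(4), $H^{-1}(w^*)$ consists of $d$ points, near each of which $H$ is an orientation preserving diffeomorphism.

Choose a homotopy $g^t\colon N\to\D^{n+1}$, $t\in[0,1]$, from $g$ to the constant map $w^*$, and consider
\[
W=\{(x,y,t)\in\Omega\times N\times[0,1]\mid s_0(x)\geq\eps_0/2,\ H(x)=g^t(y)\}.
\]
The equation is transverse at $t=0$ and at $t=1$. Add $t(1-t)v$ to $g^t$, for a small generic $v\in\C^{n+1}$. By Sard's theorem, the equation becomes transverse everywhere, including on the face $s_0=\eps_0/2$. Since $H$ is proper, $W$ is a compact manifold. The derivative of the equation and the framing of $N$ make the projection $W\to M$ a normal map.

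The boundary of $W$ has three parts. At $t=0$ it is $M'$, with the normal map $f$, by Proposition~\ref{prop:geometry}. At $t=1$ it consists of $d$ copies of the framed manifold $N$, all with the same sign and each mapping to a point. These contribute $\pm d\,[N]=0$.

On the face $s_0=\eps_0/2$ we have $H=0$. This part is therefore a union of copies of $M$, one for each zero of the homotopy. Each copy maps by the identity. Its bundle data differ from the standard data by a constant linear map, the derivative of the homotopy at the zero. So it contributes $\pm[M,\mathrm{id}]$ according to the sign of that zero. The signed number of zeros is the degree of $g$, up to a sign depending only on conventions.

Hence $[M',f]=\pm[M,\mathrm{id}]$, and the sign changes with $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Homotope $\xi$ to a contact structure. Carry out the construction of Section~\ref{sec:existence} with $N$ from Example~\ref{ex:torus}. Take $d$ to be the order of $[N]$ in the finite group $\Omega^{\mathrm{fr}}_{2n+1}$, and choose $e$ as in Proposition~\ref{prop:bordism}. The forms in the theorem are the restrictions to $M'$ of $p^*\tau$ and $\lambda_0+\beta$.

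By Lemma~\ref{lem:connected}, $M'$ is connected. The foliation $\F'$ is transversely affine, since it is pulled back from $N$. Proposition~\ref{prop:geometry} and Lemma~\ref{lem:contact} give (1) and the transversality in (2). A closed Reeb orbit is a closed transversal to $\F'$, so $p$ maps it to a closed transversal to $\F$. That loop is not contractible, and so neither is the orbit. Finally, (3) follows from \eqref{eqn:bundle} and Proposition~\ref{prop:bordism}, because bordant maps have the same degree.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bordism}]
Represent the class by a map $M\to X$ with $M$ connected, and give $M$ an almost contact structure inducing its stable complex structure. A normal bordism from $M'$ to $M$ is a stably complex bordism over $X$. If $M$ is framed, then $\xi$ is stably trivialized and the normal bordism is a framed bordism.

Conversely, every contact manifold is stably complex, which gives the statement about homology classes. The last assertion follows because $\Omega^U_*(X)\to H_*(X;\mathbb Z)$ is rationally surjective.
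\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:retract}]
The complex is homotopy equivalent to a Weinstein domain $Q$ of dimension $2n$. This follows from Eliashberg's theorem \cite{CE} for $n\geq3$, and from Legendrian handle attachment \cite{Go} for $n=2$. Let $M=\partial(Q\times\overline\D)$, and use its open book with page $Q$ and trivial monodromy to define $H_0$.

Fix $y\in N_0$. The level set $\{H_0=g_0(y)\}$ is a graph over a page. Remove from it the collar where $s_1>\eps_1$, and call the result $Q'$. The functions $H_1,\dots,H_n$ vanish on $Q'$, so $Q'\times\{y\}\subset M'$. The composition
\[
Q'\longrightarrow M'\xrightarrow{\ f\ }M\longrightarrow Q
\]
is a homotopy equivalence. For the statement about groups, take a presentation complex.
\end{proof}

\section{Questions}

\begin{itemize}[wide]
\item Can $M'$ be taken equal to $M$ when $n\geq2$, if we allow contractible Reeb orbits? The additional topology of $M'$ comes from the tower $N_0\subset\dots\subset N_n$. It would be natural to look for towers with smaller complements $N_j\setminus N_{j-1}$. The transverse structure would have to change as well, since a closed manifold with finite fundamental group has no transversely affine foliation.

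\item Which foliations have an admissible form? In dimension three, Zung's theorem says that the absence of an invariant transverse measure is enough. In higher dimensions, is it enough to have an exact 2-form that is symplectic on the leaves? Starting from such a form $d\beta$, one may add an exact form to $\beta$ and rescale $\tau$. We do not know whether these changes can always achieve $\{\eta,\beta\}<1$.

\item What is the cylindrical contact homology of $M'$? Over the link $N_0$, the manifold $M'$ contains bundles whose fibre is the page of the open book of $M$. How much of the fixed point Floer homology of the monodromy can be recovered from the contact structure on $M'$?
\end{itemize}

\begin{thebibliography}{MNW13}
\bibitem[BM21]{BM} M. Bertelson and G. Meigniez, \emph{Conformal symplectic structures, foliations and contact structures}, arXiv:2107.08839.
\bibitem[BEM15]{BEM} M. S. Borman, Y. Eliashberg and E. Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).
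\bibitem[Bou02]{Bo} F. Bourgeois, \emph{Odd dimensional tori are contact manifolds}, Int. Math. Res. Not. (2002).
\bibitem[BCS14]{BCS} J. Bowden, D. Crowley and A. Stipsicz, \emph{The topology of Stein fillable manifolds in high dimensions I}, Proc. Lond. Math. Soc. 109 (2014).
\bibitem[CE12]{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc., 2012.
\bibitem[DGZ14]{DGZ} M. D\"orner, H. Geiges and K. Zehmisch, \emph{Open books and the Weinstein conjecture}, Q. J. Math. 65 (2014).
\bibitem[Eli04]{El} Y. Eliashberg, \emph{A few remarks about symplectic filling}, Geom. Topol. 8 (2004).
\bibitem[ET98]{ET} Y. Eliashberg and W. Thurston, \emph{Confoliations}, Amer. Math. Soc., 1998.
\bibitem[FP21]{FP} J. Fine and D. Panov, \emph{Symplectic domination}, Bull. Lond. Math. Soc. 53 (2021).
\bibitem[Gei94]{Ge94} H. Geiges, \emph{Symplectic manifolds with disconnected boundary of contact type}, Int. Math. Res. Not. (1994).
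\bibitem[Gei97]{Ge97} H. Geiges, \emph{Constructions of contact manifolds}, Math. Proc. Cambridge Philos. Soc. 121 (1997).
\bibitem[GNT]{GNT} F. Gironella, K. Niederkr\"uger and L. Toussaint, \emph{Vanishing cycles for symplectic foliations}, preprint.
\bibitem[GY26]{GY} F. Gironella and S. Yu, \emph{On some rigidity results for high-dimensional confoliations}, arXiv:2610.13927.
\bibitem[Gir02]{Gi} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proceedings of the ICM, Beijing, 2002, Vol. II.
\bibitem[Gom98]{Go} R. Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998).
\bibitem[HM17]{HM} C.-Y. Hsiao and G. Marinescu, \emph{Szeg\H{o} kernel asymptotics and Kodaira embedding theorems of Levi-flat CR manifolds}, Math. Res. Lett. 24 (2017).
\bibitem[MT09]{MT} D. Mart\'inez Torres, \emph{The geometry of 2-calibrated manifolds}, Port. Math. 66 (2009).
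\bibitem[Mas24]{Mas} T. Massoni, \emph{Taut foliations and contact pairs in dimension three}, arXiv:2405.15635.
\bibitem[MNW13]{MNW} P. Massot, K. Niederkr\"uger and C. Wendl, \emph{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. 192 (2013).
\bibitem[McD91]{McD} D. McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. 103 (1991).
\bibitem[Mit95]{Mi} Y. Mitsumatsu, \emph{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier 45 (1995).
\bibitem[OS00]{OS} T. Ohsawa and N. Sibony, \emph{K\"ahler identity on Levi flat manifolds and application to the embedding}, Nagoya Math. J. 158 (2000).
\bibitem[Zun24]{Z} J. Zung, \emph{Reeb flows transverse to foliations}, Geom. Topol. 28 (2024).
\end{thebibliography}

\end{document}
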